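# Local Pseudorandom Generators with Linear Stretch from LPN and LWE, and Applications to Goldreich's PRG

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the standard learning parity with noise (LPN) assumption implies a pseudorandom generator with linear stretch in which every output bit depends on three seed bits. Polynomial hardness at any constant noise rate suffices. Learning with errors (LWE) likewise gives linear stretch with constant locality. As in Goldreich's proposal, the circuit is sampled once and made public. Earlier local generators based on standard assumptions had only sublinear additive stretch.

In particular, LPN implies that Goldreich's generator with the five-bit XOR-AND predicate, on an efficiently samplable hypergraph, is secure at linear stretch against all polynomial-size adversaries. We also obtain hardness of refuting semirandom $k$-XOR at every constant density. From low-noise LPN we obtain semi-honest two-party computation with constant computational overhead.

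Our main tool is an unconditional data structure for a product of an $N\times N^{\alpha}$ matrix and an $N^{\alpha}\times N$ matrix. It uses an arbitrarily small constant fraction of $N^2$ cells and returns any entry after an absolute constant number of probes. It also computes the whole product in $O(N^2)$ operations.

## 1 Introduction

A pseudorandom generator (PRG) is *local* if each of its $m$ output bits depends on a constant number of its $n$ seed bits. Can a local generator stretch its seed by a constant factor and be provably secure under a standard assumption?

The best-known candidate is Goldreich's [Gol00]. Much of the evidence for it consists of lower bounds against restricted attacks, such as linear tests, algebraic methods and semidefinite programs [MST06, AL16, KMOW17]. Garg, Kothari and Raz [GKR20] added streaming algorithms that have sublinear memory and see a random hypergraph one edge at a time. Security against all efficient adversaries calls for a reduction. Recent attacks on some expanding hypergraphs [BLRS26, HS26] give a further reason to want one.

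Applebaum, Ishai and Kushilevitz [AIK06, AIK09] built local generators from standard assumptions, but with $m=n+o(n)$. The question of linear stretch goes back to [CM01, MST06, AIK06]. To our knowledge, every answer so far has assumed the hardness of a problem that is itself local. The assumptions used are Alekhnovich's sparse noisy equations [Ale03, AIK08], one-wayness of random local functions [App13, AK19], and exponentially hard local one-way functions [App17]. Even without locality, the fastest linear-stretch generator from standard LPN had quasilinear circuit size [ACPS09].

We answer the question under each of LPN and LWE.

### 1.1 Our Results

We use two assumptions, stated formally in Section 2. Both concern uniformly random *dense* equations and polynomial-size adversaries.

1. **$\mathrm{LPN}_\eta$:** linear equations over $\mathbb F_2$, each flipped with probability $\eta$, are pseudorandom.
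2. **LWE:** linear equations modulo a polynomially large $q$, with small errors, are pseudorandom. This follows from the worst-case quantum hardness of lattice problems [Reg09].

Unless stated otherwise, a generator is a public circuit drawn by an efficient sampler.

**Theorem 1.1 (Local Generators from LPN).** *Assume $\mathrm{LPN}_\eta$ for some constant $\eta<1/2$. Then for some constant $\delta>0$ there is a PRG with locality $3$ and $m\ge(1+\delta)n$. For every constant $C$ there is a PRG with constant locality and $m\ge Cn$.*

**Tightness:** A map of locality $2$ can be inverted by solving 2-SAT. At locality $3$ the stretch factor cannot exceed $4$ [CM01]. So the first generator has optimal locality, and its stretch has the largest order possible at that locality.

**Theorem 1.2 (Local Generators from LWE).** *Assume LWE. For every constant $C$ there is a PRG with constant locality and $m\ge Cn$.*

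Both theorems come from a reduction that makes noisy equations sparse without changing the noise.

**Theorem 1.3 (Dense vs Sparse Equations).** *There is an absolute constant $k$ such that the following holds for every constant integer $\Delta\ge1$ and every polynomially bounded modulus $q$. One can efficiently sample a matrix $A\in\{0,1\}^{\Delta n\times n}$ with $k$ ones in each row and $O(\Delta)$ ones in each column. If dense equations over $\mathbb Z_q$ with noise distribution $\chi$ are pseudorandom, then $Ax+e$ is pseudorandom given $A$, where $x\in\mathbb Z_q^n$ is uniform and $e\sim\chi^{\Delta n}$.*

The closest earlier reduction is due to Bangachev, Bresler, Tiegel and Vaikuntanathan [BBTV24]. It has the advantage of producing random supports. However, it starts from dimension $O(k\log n)$, so it gives no superpolynomial hardness for constant $k$.

Theorem 1.3 rests on a data structure for thin matrix products (Theorem 4.1), which also gives the following.

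**Theorem 1.4 (Thin Matrix Products).** *Over any commutative ring, the product of an $N\times D$ matrix and a $D\times N$ matrix has an arithmetic circuit of size $O(N^2)+N\cdot D^{O(1)}$. In particular, the size is $O(N^2)$ when $D\le N^\alpha$, for an absolute constant $\alpha>0$.*

Coppersmith [Cop82] obtained $N^2\operatorname{polylog}N$ from an identity of Schönhage [Sch81]. The number of multiplications is studied further in [Thin26]; Theorem 1.4 counts additions as well.

Our starting point is the discovery by Alman and Vassilevska Williams [AV26] that Schönhage's identity gives a data structure for the entries of a thin product. Theirs saves a power of $D$ in preprocessing and has query time $D^{\varepsilon}$. Ours saves a constant factor in space and has query time independent of $D$, which is what a local generator needs.

### 1.2 Applications to Goldreich's Generator

Goldreich's generator applies one predicate to the seed bits named by each edge of a public hypergraph. A much-studied choice is the XOR-AND predicate $x_1\oplus x_2\oplus x_3\oplus x_4x_5$ of [MST06].

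**Corollary 1.5.** *Assume $\mathrm{LPN}_\eta$ for some constant $\eta<1/2$. For some $\delta>0$, Goldreich's generator with the XOR-AND predicate is pseudorandom on an efficiently samplable hypergraph with at least $(1+\delta)n$ edges.*

Here the adversary knows the whole hypergraph and may use any polynomial amount of time and memory. On the other hand, our hypergraph is structured and our constants are very large. We do not prove security for uniformly random hypergraphs or for polynomial stretch.

### 1.3 Applications to Refuting Semirandom CSPs

A semirandom $k$-XOR instance has an arbitrary hypergraph and uniformly random right-hand sides. At a large constant density, no assignment satisfies much more than half of the constraints. Efficient algorithms are known to certify this when there are $n^{k/2}\operatorname{polylog}n$ constraints [AGK21]. We derive a semirandom XOR analogue of Feige's hypothesis [Fei02] from LPN.

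**Corollary 1.6.** *Assume $\mathrm{LPN}_\eta$, let $k$ be as in Theorem 1.3, and fix any integer $\Delta\ge1$ and any $\varepsilon>0$. No polynomial-time algorithm can, for every $k$-uniform hypergraph with $\Delta n$ edges and with probability at least $1/2$ over the right-hand sides, certify that at most a $1-\eta-\varepsilon$ fraction of the constraints is satisfiable.*

### 1.4 Applications to Cryptography with Constant Overhead

Ishai, Kushilevitz, Ostrovsky and Sahai [IKOS08] showed that secure computation can cost only a constant factor more than computation in the clear. They assumed oblivious transfer (OT) and a local PRG with polynomial stretch; see also [BCG+23]. We replace the latter assumption by dense LPN.

**Theorem 1.7 (Constant Overhead).** *Let $\lambda$ be the security parameter.*

1. *Assume $\mathrm{LPN}_\eta$ for some constant $\eta<1/2$. There is a seed length $n=\operatorname{poly}(\lambda)$ such that, for every polynomial $m>n$, some PRG with $m$ outputs has circuit size $O(m)$. This PRG is a fixed function, with no sampled index.*
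2. *Assume semi-honest OT and $\mathrm{LPN}_\eta$ with $\eta=\lambda^{-\varepsilon}$ for some constant $0<\varepsilon<1$. Then every two-party Boolean circuit of size $S$ has a semi-honest secure protocol whose parties have total circuit size $O(S)+\operatorname{poly}(\lambda)$.*

For $\varepsilon>1/2$, the LPN assumption already implies OT [DGH+20].

## 2 Preliminaries

Logarithms are base $2$, and $\mathrm H$ denotes Shannon entropy. The letter $U$ denotes an independent uniform string of the appropriate length and alphabet. We write $\approx$ for indistinguishability, with negligible advantage, by circuits of size $\operatorname{poly}(\lambda)$.

### Noisy Linear Equations

**Definition 2.1.** Let $q\le\operatorname{poly}(\lambda)$, and let $\chi$ be an efficiently samplable distribution on $\mathbb Z_q$. *Dense equations with noise $\chi$ are pseudorandom* if $(B,Bx+e)\approx(B,U)$ for every polynomial $M$. Here $B\in\mathbb Z_q^{M\times\lambda}$ and $x\in\mathbb Z_q^\lambda$ are uniform, and $e\sim\chi^M$.

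$\mathrm{LPN}_\eta$ is the case $q=2$ and $\chi=\mathrm{Ber}(\eta)$. By *LWE* we mean that the assumption holds for some $q\to\infty$ and some $\chi$ for which
$$\hat\chi:=\mathbb E_{e\sim\chi}\exp(2\pi \mathrm i\,e/q)$$
has absolute value at least a constant $\gamma_0>0$. This includes rounded Gaussian noise of width $\alpha q$, for a constant $0<\alpha<1$ and a prime $q>2\sqrt\lambda/\alpha$. Regev [Reg09] proved that case from the quantum hardness of approximating the shortest independent vectors problem within $\tilde O(\lambda)$.

### Generators

**Definition 2.2.** A *PRG* is an efficient randomized algorithm that, given $1^\lambda$, outputs a circuit $G:\{0,1\}^{n}\to\{0,1\}^{m}$ with $m>n$ and $(G,G(U))\approx(G,U)$. Its *locality* is the largest number of seed bits on which an output bit depends.

We will use the standard *iteration*: release the last $m-n$ output bits and apply $G$ again to the first $n$. Polynomially many rounds preserve pseudorandomness, by a hybrid argument.

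### Known Tools

**Theorem A [SS96].** *For every $\varepsilon>0$ there is $\delta>0$ such that, for all large $N$, one can efficiently construct a binary matrix with $N$ rows, at most $\varepsilon N$ columns and $O_\varepsilon(1)$ ones per row, in which every set of at most $\delta N$ rows is linearly independent.*

This is the transposed parity-check matrix of an expander code. Deleting rows gives all large lengths.

**Theorem B [Pin73].** *For $t\le J$ there is an acyclic network with $J$ inputs, $t$ outputs and $O(J)$ edges in which any $t$ inputs can be joined to the outputs by vertex-disjoint paths.*

**Theorem C [GMW87].** *A two-party circuit of size $S$ can be evaluated with semi-honest security using $O(S)$ bit-OTs and $O(S)$ further gates.*

## 3 Overview of the Proofs

**Embedding dense equations in a sparse code.** Take many independent secrets $a_i$ and many public coefficient vectors $b_j$. The array $\langle a_i,b_j\rangle$ becomes pseudorandom when noise is added. The same is then true of a random word of *any* linear code that contains all these arrays, since the code is invariant under adding them. So it suffices to find such a code with low rate and a sparse generator matrix. This is a data structure problem: store fewer numbers than there are entries, and recover each entry from a constant number of them.

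**One step.** Schönhage's identity packs $s^2$ products into an $s\times s$ grid. Suppose that other users of the grid have added a term $P^x$ to each left factor in row $x$, and a term $Q^y$ to each right factor in column $y$. Then
$$\sum_{x,y}(f^{xy}+P^x)(g^{xy}+Q^y)$$
differs from $\sum_{x,y}f^{xy}g^{xy}$ by only $2s$ products. Thus many matrices can share one stored table, and each is left with a much shorter inner product to compute. To make the interference take this form, we index rows and columns by strings and give each matrix its own position in those strings.

**Many steps with the same probes.** We repeat this step about $\log D$ times. If every repetition reads the same cells, their contents can be added in advance, and the query time stays constant. The difficulty is that each step makes the interference depend on one more position, and that position cannot safely be used again.

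We therefore arrange the tables in a graph of large girth and give each table five parents. Each interference term is routed separately, through a parent where it meets no position that it has used. For a random assignment of positions, a fixed-point estimate shows that every term can always keep three of its five choices. A left term and a right term then have a choice in common, so their product can be processed. The routing is similar in spirit to that in nonblocking networks [FFP88].

**From equations to generators.** Following the plan of [AIK08], we sample the noise locally and output the unused randomness as well. LWE needs one more idea, since its symbols have growing length. We pass each equation through a four-valued channel whose probabilities are trigonometric polynomials of degree one. Each variable occurs in boundedly many equations, so only boundedly many of its moments matter. It can therefore be replaced, with no error, by a variable of constant support.

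## 4 Thin Matrix Products with Constant Query Time

Throughout, $s=2^{11}$ and $K=s^2$. We use only that $100(10s+1)\le K/2$.

**Theorem 4.1.** *Let $D\ge2$ and $L\ge20K$ be integers, and let $\mu=\lceil\log D\rceil$. In expected time $D^{O(L^2)}$ one can construct sets of cells $O_0,\dots,O_\mu$, and integer linear maps $\Phi_o,\Psi_o$ with $K$ outputs for each cell $o$, with the following properties.*

1. *$O_0=V^*\times I\times I$ for some sets $V^*$ and $I$, and $D\le|O_0|\le D^{O(L^2)}$. Moreover, $|O_{\tau+1}|\le(20K/L)\,|O_\tau|$.*
2. *For $\tau<\mu$, each $o\in O_\tau$ reads a set $\Gamma(o)\subseteq O_{\tau+1}$ of exactly $5K$ cells. Cells of $O_\mu$ read nothing. Each cell is read by at most $L$ cells.*
3. *For every commutative ring $R$ and all $a,b:V^*\times I\to R^D$, the values defined by*
$$T(o)=\langle\Phi_o(a),\Psi_o(b)\rangle+\sum_{o'\in\Gamma(o)}T(o')\tag{4.1}$$
*satisfy $T(u,i,j)=\langle a(u,i),b(u,j)\rangle$ for every $(u,i,j)\in O_0$.*

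### 4.1 Formal Setup

**Lemma 4.2.** *In time $L^{O(\mu)}$ one can construct a graph with levels $V_0,\dots,V_\mu$ and girth greater than $4\mu+2$ with the following properties. For $\tau<\mu$, each node of $V_\tau$ has five parents in $V_{\tau+1}$, and $|V_\tau|\ge(L/10)|V_{\tau+1}|$. Each node has at most $L$ children.*

*Proof.* Start with $8(L+5)^{4\mu+1}$ isolated nodes in $V_\mu$ and build downward. Call a node of $V_{\tau+1}$ *open* if it has fewer than $L$ children. While there are five open nodes at pairwise distance greater than $4\mu$, give them a new common child. Every cycle created in this way has length greater than $4\mu+2$.

When the process stops, four balls of radius $4\mu$ cover the open nodes. So at most $4(L+5)^{4\mu+1}\le|V_{\tau+1}|/2$ nodes are open. Counting edges gives $L|V_{\tau+1}|/2\le5|V_\tau|\le L|V_{\tau+1}|$. ∎

**Cells.** Put $\Lambda=24L^2\mu$, and give each node $u$ a label $\ell(u)\in[\Lambda]$. The cells of $u\in V_\tau$ are the triples $(u,i,j)$ with $i,j\in[s]^{\Lambda+\tau}$.

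For $x\in[s]$, let $i\circ_u x$ be the string obtained by inserting $x$ into $i$ so that it occupies position $\ell(u)$. Define
$$\Gamma(u,i,j)=\{(v,\ i\circ_u x,\ j\circ_u y): v\text{ is a parent of }u,\ \ x,y\in[s]\}.$$
A cell of $v$ is read by exactly one cell of each child of $v$. This gives property 2.

**States.** The insertion moves the old positions by the increasing bijection
$$\iota_u:[\Lambda+\tau]\to[\Lambda+\tau+1]\setminus\{\ell(u)\}.$$
A *state* is a pair $(u,S)$ with $u\in V_\tau$ and $S\subseteq[\Lambda+\tau]$. The set $S$ will record the positions that a term has already used.

**Definition 4.3.** Every state is *$0$-safe*. Given a state $(u,S)$, put $S'=\iota_u(S)\cup\{\ell(u)\}$. A parent $v$ of $u$ is an *$h$-exit* of $(u,S)$ if both of the following hold.

- (E1) The state $(v,S')$ is $h$-safe.
- (E2) For every child $u'\ne u$ of $v$, we have $\ell(u')\notin S'$, and the state $(u',\iota_{u'}^{-1}(S'))$ is $h$-safe.

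A state is *$(h+1)$-safe* if it has at least three $h$-exits.

By induction on $h$, every $(h+1)$-safe state is $h$-safe. No state at level $\mu$ is $1$-safe.

**Lemma 4.4.** *Choose the labels independently and uniformly. For each $u_0\in V_0$, the state $(u_0,\emptyset)$ is $\mu$-safe with probability at least $1-p$, where $p=1/(24L^2)=\mu/\Lambda$.*

*Proof.* The ball of radius $2\mu$ around $u_0$ is a tree. Root it at $u_0$. Strengthen Definition 4.3 by allowing a parent of $u$ to be an exit only if it is farther from $u_0$ than $u$ is. For fixed $S$, the safety of $(u,S)$ now depends only on the labels in the subtree rooted at $u$.

We prove the following by induction on $h$, writing $r=\mu-h$.

> If $u$ has depth at most $2r$ and level at most $r$, and $|S|\le r$, then, conditioned on any value of $\ell(u)$, the state $(u,S)$ fails to be $h$-safe with probability at most $p$.

The case $h=0$ is trivial. Let $h\ge1$ and fix $\ell(u)$. This fixes $S'$, which has size at most $r+1\le\mu$. At least four parents of $u$ are farther from the root than $u$. Choose four, and let $v$ be one of them.

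The other children of $v$ lie in the subtree rooted at $v$, at depth at most $2r+2$. Each has its label in $S'$ with probability at most $\mu/\Lambda=p$. The induction hypothesis applies to $v$, and to each of these children once its label is fixed. Hence $v$ fails to be an $(h-1)$-exit with probability at most
$$p+(L-1)\cdot2p\le2Lp.$$

The four subtrees are disjoint, so these four failures are independent. At least two of them occur with probability at most $\binom42(2Lp)^2=p$. This completes the induction, and $h=\mu$ gives the lemma. ∎

By Markov's inequality, with probability at least $1-2p$, at least half of the nodes $u\in V_0$ have $(u,\emptyset)$ $\mu$-safe. There are $D^{O(L^2)}$ states, so we can test this by dynamic programming and resample until it holds. Fix such labels. Let $V^*$ consist of $\lceil|V_0|/2\rceil$ of these nodes, and let $I=[s]^\Lambda$.

### 4.2 Halving the Number of Products

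A *table* $F$ assigns an element of $R$ to every cell of every node. Tables are added and multiplied pointwise, and we write $F_u(i,j)=F(u,i,j)$. Define
$$(\Sigma F)(o)=\sum_{o'\in\Gamma(o)}F(o'),\qquad \operatorname{val}(F)=\Big(\sum_{t=0}^{\mu}\Sigma^tF\Big)\Big|_{\text{level }0}.$$
Since $\Sigma^{\mu+1}=0$, we have
$$\operatorname{val}(\Sigma Z)=\operatorname{val}(Z)\quad\text{whenever $Z$ vanishes on level }0.\tag{4.2}$$

A *left table of order $h$* is a table $f$ together with decompositions $f_u=\sum_Sf_{u,S}$. The sum ranges over the $h$-safe states $(u,S)$. The component $f_{u,S}(i,j)$ may depend arbitrarily on $i$, but depends on $j$ only through the positions in $S$.

A *right table of order $h$* is defined in the same way, with $i$ and $j$ exchanged. A *product of order $h$* is a left table of order $h$ times a right table of order $h$. A table of order $h+1$ also has order $h$.

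**Lemma 4.5.** *If $F$ is a sum of $K$ products of order $h+1$, then there is a sum $F'$ of $K/2$ products of order $h$ with $\operatorname{val}(F')=\operatorname{val}(F)$. The components of the new left tables are fixed integer linear functions of the components of the old left tables. The same holds on the right.*

*Proof.* Write $F=\sum_{x,y\in[s]}f^{xy}g^{xy}$, and number the parents of each node from $1$ to $5$.

*The case of a common exit.* Suppose first that each node $u$ below level $\mu$ has a parent $v(u)$ that is an $h$-exit of every state $(u,S)$ occurring in these tables. Define functions on the cells of $v(u)$ by
$$f^{\uparrow u}(i\circ_ux,\ j\circ_uy)=f_u^{xy}(i,j),\qquad g^{\uparrow u}(i\circ_ux,\ j\circ_uy)=g_u^{xy}(i,j).$$
Then put
$$\bar f_v=\sum_{u:\,v(u)=v}f^{\uparrow u},\qquad \bar g_v=\sum_{u:\,v(u)=v}g^{\uparrow u},\qquad Z=\bar f\,\bar g.$$

The components indexed by $(u,S)$ contribute to $\bar f_{v(u)}$ a function that depends on the column string only through $S'=\iota_u(S)\cup\{\ell(u)\}$. By (E1), $\bar f$ is a left table of order $h$. Symmetrically, $\bar g$ is a right table of order $h$. The table $Z$ vanishes on level $0$.

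Now fix a node $u$ and any one of its five parents $v$. Let $\beta=1$ if $v=v(u)$, and $\beta=0$ otherwise. Separating the contribution of $u$ from those of the other children of $v$, we get
$$\bar f_v(i\circ_ux,\ j\circ_uy)=\beta f_u^{xy}(i,j)+P^x(i,j),$$
$$\bar g_v(i\circ_ux,\ j\circ_uy)=\beta g_u^{xy}(i,j)+Q^y(i,j).$$
To justify this, consider a left component sent to $v$ by another child. It depends on the column string only through its own set $S'$. By (E2), $\ell(u)\notin S'$, so the component does not depend on $y$. As a function of $j$, it depends only on the positions in $\iota_u^{-1}(S')$, and $(u,\iota_u^{-1}(S'))$ is $h$-safe by (E2). So $P^x$ has, at $u$, the decomposition required of a left table of order $h$. Symmetrically, $Q^y$ does not depend on $x$ and has the decomposition required of a right table of order $h$.

Multiplying and summing gives a form of Schönhage's identity. With the arguments $(i,j)$ suppressed on the right, it reads
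$$\sum_{x,y}Z_v(i\circ_ux,\ j\circ_uy)=\beta F_u+\sum_xP^x\Big(\beta\sum_yg_u^{xy}\Big)+\sum_y\Big(\sum_x\big(\beta f_u^{xy}+P^x\big)\Big)Q^y.\tag{4.3}$$

Sum (4.3) over the five parents, exactly one of which has $\beta=1$. Doing this at every node gives $\Sigma Z=F+Y$, where $Y$ is a sum of $10s$ products of order $h$. At level $\mu$ both $\Sigma Z$ and $F$ vanish, and we take $Y=0$ there. By (4.2),
$$\operatorname{val}(F)=\operatorname{val}(\bar f\,\bar g-Y),$$
and $\bar f\,\bar g-Y$ is a sum of $10s+1$ products of order $h$.

*The general case.* For each $(h+1)$-safe state, fix three $h$-exits and record their numbers as a $3$-subset of $[5]$. Grouping components by this subset splits every left or right table into ten tables. So $F$ splits into $100$ sums of $K$ products, one for each pair of $3$-subsets.

Any two $3$-subsets of $[5]$ intersect. Hence each of these sums has a common exit at every node, and the first case applies. In total we obtain $100(10s+1)\le K/2$ products. All choices were independent of the values in the tables, which gives the claim about linearity. ∎

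### 4.3 Proof of Theorem 4.1

For $d\in[D]$ and $u\in V^*$, put
$$f^d_u(i,j)=a(u,i)_d,\qquad g^d_u(i,j)=b(u,j)_d,$$
and let both tables vanish at all other nodes. These are left and right tables of order $\mu$, using only $S=\emptyset$. The table $F=\sum_df^dg^d$ is supported on level $0$, so $\operatorname{val}(F)$ consists of the desired inner products.

Pad $F$ with zeros to a sum of $2^\mu K$ products. Apply Lemma 4.5 to groups of $K$ products, and repeat for $\mu$ rounds. We obtain a sum $F^*$ of $K$ products with $\operatorname{val}(F^*)=\operatorname{val}(F)$.

Let $\Phi_o(a)$ list the values at $o$ of the $K$ left tables, and let $\Psi_o(b)$ list those of the right tables. The table $T=\sum_t\Sigma^tF^*$ satisfies $T=F^*+\Sigma T$, which is (4.1). On level $0$ it equals $\operatorname{val}(F)$. This proves property 3.

Let $O_0$ be the set of cells of $V^*$, and let $O_\tau$ be the set of cells of $V_\tau$ for $\tau\ge1$. A parent has $K$ times as many cells as a child, so Lemma 4.2 gives $|O_{\tau+1}|\le(20K/L)|O_\tau|$. Also
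$$D\le s^{2\Lambda}\le|O_0|\le L^{O(\mu)}s^{2\Lambda}=D^{O(L^2)}.$$
Finally, $\Phi$ and $\Psi$ are compositions of $O(\mu)$ explicit integer linear maps of size $D^{O(L^2)}$, so they can be computed in the stated time. ∎

### 4.4 Proof of Theorem 1.4

Take $L=40K$. There are then at most $2|O_0|=D^{O(1)}$ cells.

After padding, split the rows of the first matrix into bands of $|I|$ rows. Split the columns of the second matrix into bands of $|V^*||I|$ columns. A row band defines an input $a$, with $a(u,i)$ equal to its $i$th row. A column band defines an input $b$.

Compute all $\Phi_o(a)$ once for each row band, and all $\Psi_o(b)$ once for each column band. This costs $N\cdot D^{O(1)}$. For each pair of bands, (4.1) then gives $|O_0|$ entries of the product in $O(|O_0|)$ operations. ∎

**Remark 4.6.** For general $L$, store the values $\Phi_o,\Psi_o$ of each band, and the values of $T$ on $O_1$ for each pair of bands. This takes $(20K/L)N^2+N\cdot D^{O(L^2)}$ ring elements. Each entry of the product is determined by $7K$ of them, in fixed locations.

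## 5 Local Generators from Noisy Linear Equations

### 5.1 Proof of Theorem 1.3 and Corollary 1.6

Let $k=5K+1$. Apply Theorem 4.1 with $R=\mathbb Z_q$, $D=\lambda$ and $L=60K\Delta$. Put $M=3\Delta q^K$, and choose independent uniform maps
$$b^1,\dots,b^M:V^*\times I\to\mathbb Z_q^\lambda.$$

The rows of $A$ are the pairs $(t,o)\in[M]\times O_0$, so there are $m=M|O_0|$ of them. The columns are of two kinds.

1. There is a column $(t,o')$ for each $t\in[M]$ and $o'\in O_1$. It has a one in row $(t,o)$ whenever $o'\in\Gamma(o)$. There are at most $m/(3\Delta)$ such columns.
2. Classify the rows $(t,o)$ by the pair $(o,\Psi_o(b^t))\in O_0\times\mathbb Z_q^K$. Cut each class into groups of $L$ rows and at most one smaller group. The indicator of each group is a column. There are at most $m/L+|O_0|q^K\le2m/(3\Delta)$ such columns.

Add zero columns until there are $n=m/\Delta\ge\lambda$. Each row has $k$ ones, and each column has at most $L$.

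For $a:V^*\times I\to\mathbb Z_q^\lambda$, define $y(a)\in\mathbb Z_q^m$ by
$$y(a)_{t,(u,i,j)}=\langle a(u,i),b^t(u,j)\rangle.$$
This vector lies in the column span of $A$. Indeed, give column $(t,o')$ the coefficient $T(o')$ computed from $(a,b^t)$. Give each group in the class $(o,c)$ the coefficient $\langle\Phi_o(a),c\rangle$. By (4.1), the resulting combination is $y(a)$.

Let $a$ be uniform and write $b=(b^1,\dots,b^M)$. For fixed $(u,i)$, the corresponding coordinates of $y(a)+e$ are $M|I|$ noisy equations in the secret $a(u,i)$, with independent uniform coefficient vectors. Different pairs $(u,i)$ have independent secrets and noise, so a reduction that knows $b$ can generate all the other coordinates itself. There are polynomially many pairs, and a hybrid argument gives
$$(b,\ y(a)+e)\approx(b,U).$$

Compute $A$ from $b$, and add $Ax'$ to the second component for a uniform $x'$. For all fixed $a$ and $b$, the vector $Ax'+y(a)$ is uniform on the column span of $A$. Hence $(A,Ax+e)\approx(A,U)$. ∎

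For Corollary 1.6, take $q=2$. With overwhelming probability, $x$ satisfies more than a $1-\eta-\varepsilon$ fraction of the equations with right-hand side $Ax+e$. On such instances no valid certificate exists. An algorithm as in the corollary would therefore distinguish $Ax+e$ from $U$. ∎

### 5.2 Recycling Randomness Locally

Sampling the noise consumes more random bits than the noise contains. As in [AIK08], we recover the excess with a local extractor. We need a version that loses almost nothing at every noise rate.

**Lemma 5.1.** *Fix an integer $l\ge1$ and reals $\theta\ge0$ and $0<\varepsilon\le1$. There is $\rho>0$ such that, for all large $m$ and all functions $g_1,\dots,g_m$ on $\{0,1\}^l$, one can efficiently construct an $\mathbb F_2$-linear map $\operatorname{Ext}(r,\sigma)$, where $r=(r_1,\dots,r_m)\in\{0,1\}^{lm}$, with the following properties.*

1. *The input and output lengths do not depend on the $g_i$. We have $|\sigma|\le lm$, and the output length is at least $|\sigma|+(l-\theta-\varepsilon)m-O(1)$.*
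2. *The indices are split into fixed blocks of constant size. Each output bit is a sum of $O(1)$ fixed bits of $\sigma$ and some bits of $r$ from one fixed block. The choice of the latter depends only on the $g_i$ in that block.*
3. *Suppose that $\mathrm H(g_i(U))\le\theta$ for all but at most $\rho m$ indices. Let $r,\sigma$ be uniform and let $y=(g_i(r_i))_i$. Then $(y,\operatorname{Ext}(r,\sigma))$ is within statistical distance $2^{-\Omega(m)}$ of $(y,U)$.*

*Proof.* If $l\le\theta+\varepsilon$, use the empty map. Otherwise put $\xi=\varepsilon/5$. Let $\delta$ be given by Theorem A with parameter $\xi/l$, and put $\delta'=\xi\delta/(4l)$.

Choose a large constant block size $b\ge4/(\xi\delta)$. Put
$$N=\lfloor m/b\rfloor,\qquad w=\lfloor(l-\theta-3\xi)b\rfloor,\qquad\rho=\delta'/(4b).$$
The last $m-bN$ indices are not used by $\operatorname{Ext}$.

*One block.* Write $r^{(j)}$ and $y^{(j)}$ for the parts of $r$ and $y$ in block $j$. For a linear map $T_j:\mathbb F_2^{lb}\to\mathbb F_2^w$, define
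$$\phi_j=\sum_{\alpha\in\mathbb F_2^w\setminus\{0\}}\Big(\mathbb E\big[(-1)^{\langle\alpha,T_jr^{(j)}\rangle}\,\big|\,y^{(j)}\big]\Big)^2\le2^{lb}.$$

Suppose that every function in the block has entropy at most $\theta$. Then $-\log\Pr[y^{(j)}]$ is a sum of $b$ independent variables in $[0,l]$, each with mean at most $\theta$. By Hoeffding's inequality, $y^{(j)}$ has at least $2^{(l-\theta-\xi)b}$ preimages, except with probability $\exp(-2\xi^2b/l^2)$.

Fix such a value and choose $T_j$ uniformly. Each term of $\phi_j$ has expectation equal to the reciprocal of the number of preimages, so $\mathbb E\,\phi_j\le2^{-2\xi b}$. By Markov's inequality and averaging, for large $b$ some fixed $T_j$ satisfies
$$\Pr_{y^{(j)}}\big[\phi_j>2^{-\xi b}\big]\le\delta'/4.$$
Use the first such map. In blocks containing a function of larger entropy, use $T_j=0$.

*Combining the blocks.* Let $C$ be the matrix of Theorem A with $N$ rows. Let $\sigma$ consist of one string $\sigma_c\in\mathbb F_2^w$ for each column of $C$, and define
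$$\operatorname{Ext}(r,\sigma)_j=T_jr^{(j)}+\sum_cC_{jc}\,\sigma_c\qquad(j\in[N]).$$
Property 2 is immediate. Property 1 holds because $wN(1-\xi/l)\ge(l-\theta-5\xi)bN$.

Call block $j$ *bad* if $\phi_j>2^{-\xi b}$. At most $\rho m\le\delta'(N+1)/4$ blocks contain a function of larger entropy. The other blocks are bad independently, each with probability at most $\delta'/4$. So at most $\delta'N$ blocks are bad, except with probability $2^{-\Omega(m)}$.

Condition on such a $y$. The blocks of $r$ remain independent. The bias of $\operatorname{Ext}$ at a character $(\alpha_1,\dots,\alpha_N)\neq0$ vanishes unless $\sum_jC_{jc}\alpha_j=0$ for every $c$. In that case more than $\delta N$ of the $\alpha_j$ are nonzero, and the bias is the product of the block biases. The sum of the squared biases is therefore at most
$$\sum_{\substack{X\subseteq[N]\\|X|>\delta N}}\ \prod_{j\in X}\phi_j\ \le\ 2^N\cdot2^{lb\delta'N}\cdot2^{-\xi b(\delta-\delta')N}\ \le\ 2^{N-\xi b\delta N/2}\ \le\ 2^{-N}.$$
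By Parseval and Cauchy–Schwarz, the conditional distance from uniform is at most $2^{-N/2}$. ∎

### 5.3 Proof of Theorem 1.1 and Corollary 1.5

Adding noise preserves the LPN assumption, so we may assume that $\eta=\frac12-2^{-t-1}$ for a constant integer $t\ge1$. On a uniform input of length $l=2t$, the function
$$g(z)=z_1z_2+z_3z_4+\dots+z_{2t-1}z_{2t}$$
has distribution $\mathrm{Ber}(\eta)$. Let $\theta<1$ be its entropy, and put $\varepsilon=(1-\theta)/4$.

Take the $m\times n$ matrix $A$ of Theorem 1.3 with $\Delta\ge1/\varepsilon$. Apply Lemma 5.1 with every $g_i$ equal to $g$, and define
$$G(x,r,\sigma)=\Big(Ax+\big(g(r_1),\dots,g(r_m)\big),\ \ \operatorname{Ext}(r,\sigma)\Big).\tag{5.1}$$
Lemma 5.1 lets us replace the second component by $U$. Theorem 1.3 then lets us replace the first. So $G$ is pseudorandom.

The seed length is $O(m)$. The output is longer than the seed by at least
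$$m-n-(\theta+\varepsilon)m-O(1)\ \ge\ 2\varepsilon m-O(1).$$
Each output bit is a sum $p_1+\dots+p_d$ of $d=O(1)$ monomials of degree one or two.

To reduce the locality we use the encoding of [AIK06]. Replace each such output by the $2d$ outputs
$$p_j+z_j\qquad\text{and}\qquad w_{j-1}+z_j+w_j\qquad(j\in[d]).$$
Here $z_1,\dots,z_d,w_1,\dots,w_{d-1}$ are $2d-1$ new seed bits, and $w_0=w_d=0$. For every fixed original seed, the new outputs are uniform subject to their sum being the old output. Thus pseudorandomness and the additive stretch are preserved. The seed length is still $O(m)$, and the locality is $3$.

A constant number of iterations gives any constant stretch factor, with constant locality. This proves Theorem 1.1.

For Corollary 1.5, note that every output of the $3$-local generator is either of the form $x_1x_2+x_3$ or a sum of one, two or three distinct bits. Add four more seed bits $d_1,\dots,d_4$. Use $d_1$ and $d_2$ to supply missing linear terms, and $d_3d_4$ to supply a missing quadratic term. Every output is now XOR-AND of five distinct bits. We have added an independent, efficiently samplable string to the output, so it remains pseudorandom. ∎

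### 5.4 Proof of Theorem 1.2

For a complex number $z$ with $|z|\le1$, define a distribution on $\{\pm1,\pm \mathrm i\}$ by
$$\nu_z(\zeta)=\tfrac14\big(1+\operatorname{Re}(\bar\zeta z)\big).$$
We encode its outcome by two bits. The map $z\mapsto\nu_z$ is affine, and $\nu_0$ is uniform. The distance of $\nu_z$ from uniform is at least $|z|/4$, so Pinsker's inequality gives
$$\mathrm H(\nu_z)\le2-|z|^2/8.\tag{5.2}$$

**Claim 5.2.** *For every $L$ there is a distribution $\pi$, with rational probabilities, on $2L+1$ rational points of the unit circle, such that $\mathbb E_{z\sim\pi}\,z^j=0$ for $1\le|j|\le L$.*

*Proof.* For given points, these conditions and normalization form $2L+1$ real linear equations in the $2L+1$ weights. At the $(2L+1)$st roots of unity, the system is invertible and its solution is positive. Rational points are dense on the circle, and both properties survive a small perturbation. The perturbed system has rational coefficients, so its solution is rational. ∎

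**Parameters.** We fix the following constants, in order.

1. Put $c=\gamma_0^2/32$. Choose $\Delta$ so that $(\log(2L+2)+1)/\Delta\le c/4$, where $L=60K\Delta$. Take $\pi$ from Claim 5.2.
2. Let $Q$ be a common denominator for the real and imaginary parts of all products of $k$ points in the support of $\pi$. Choose an integer $t\ge0$ with $\gamma:=Q/2^t\in(\gamma_0/2,\gamma_0]$. If $z$ is such a product, or is zero, then $\nu_{\gamma z}$ can be sampled exactly from $l=t+2$ bits.
3. Let $\rho$ be given by Lemma 5.1 for the parameters $(l,\,2-c,\,c/4)$.
4. Let $\pi'$ equal $0$ with probability $p\le\rho/(2k)$, and follow $\pi$ otherwise. We can choose $p$ so that $\pi'$ is exactly samplable from a constant number $l'$ of bits. Indeed, let $Q'$ be a common denominator of the probabilities of $\pi$, and take $1-p=Q'\lfloor2^{l'}/Q'\rfloor/2^{l'}$ with $l'$ large.

**The generator.** Take the $m\times n$ matrix $A$ from Section 5.1, and let $A_i$ be the support of its $i$th row. The seed is $(r',r,\sigma',\sigma)$.

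Use $r'_j$ to sample $z_j\sim\pi'$ for each $j\in[n]$. Use $r_i$ to sample
$$y_i=g_i(r_i)\sim\nu_{\gamma\prod_{j\in A_i}z_j}\qquad(i\in[m]).$$
The output is
$$\big(y,\ \operatorname{Ext}(r,\sigma),\ \operatorname{Ext}'(r',\sigma')\big).$$
Here $\operatorname{Ext}$ comes from Lemma 5.1 for the functions $g_i$, with the parameters in step 3. The map $\operatorname{Ext}'$ comes from the same lemma for $n$ copies of the sampler of $\pi'$, with parameters $(l',\,\log(2L+2),\,1)$.

Each function $g_i$ is determined by $kl'$ seed bits. By property 2 of the lemma, the locality is constant. The seed length is $O(m)$, and the additive stretch is at least
$$2m-(2-c+c/4)m-(\log(2L+2)+1)n-O(1)\ \ge\ cm/2-O(1).$$

**Security.** The first two components depend on $r'$ only through $z$, so we may replace $\operatorname{Ext}'$ by $U$.

Let $X=\{j:z_j=0\}$. The expected number of rows meeting $X$ is at most $kpm\le\rho m/2$, and each $z_j$ affects at most $L$ rows. By McDiarmid's inequality, at most $\rho m$ rows meet $X$, except with probability $2^{-\Omega(m)}$. For every other row, $g_i$ has entropy at most $2-c$, by (5.2). Conditioning on $z$, we may therefore replace $\operatorname{Ext}$ by $U$. It remains to prove that $(A,y)\approx(A,U)$.

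Fix $A$ and $X$. The probability of a given string $y$ is
$$\mathbb E_z\prod_{i=1}^m\nu_{\gamma\prod_{j\in A_i}z_j}(y_i).$$
For $j\notin X$ we have $\bar z_j=z_j^{-1}$, and $j$ occurs in at most $L$ rows. So the product is a Laurent polynomial in which each such $z_j$ has exponent between $-L$ and $L$.

For large $\lambda$ we have $q>L$. A uniform $q$th root of unity then has the same moments as $\pi$ in this range. Hence the distribution of $y$ is *exactly* unchanged if we set $z_j=\omega^{x_j}$ for $j\notin X$, where $\omega=\exp(2\pi \mathrm i/q)$ and $x\in\mathbb Z_q^n$ is uniform.

Now consider the following reduction, which receives $(A,v)$ with $v\in\mathbb Z_q^m$. It samples $X$. It draws $y_i$ from $\nu_0$ if $A_i$ meets $X$, and otherwise from
$$\nu_{(\gamma/\hat\chi)\,\omega^{v_i}}.$$
This is well defined because $\gamma\le|\hat\chi|$, and it can be implemented with exponentially small error.

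If $v=Ax+e$, averaging over the independent $e_i$ gives the distribution just described, since $z\mapsto\nu_z$ is affine. If $v$ is uniform, then $y$ is uniform. By Theorem 1.3, $(A,y)\approx(A,U)$. Iteration gives every constant stretch factor. ∎

## 6 Cryptography with Constant Overhead

### 6.1 Proof of Theorem 1.7, Part 1

We follow the matrix construction of [ACPS09]. Let $N$ be a sufficiently large polynomial in $\lambda$. Take $g$ and $\operatorname{Ext}$ as in (5.1), with $m=N^2$. For $B\in\mathbb F_2^{N\times\lambda}$ and $S\in\mathbb F_2^{\lambda\times N}$, consider the map
$$(B,S,r,\sigma)\ \mapsto\ \big(B,\ BS+(g(r_i))_{i\in[N^2]},\ \operatorname{Ext}(r,\sigma)\big).$$
It is pseudorandom by Lemma 5.1 and a hybrid argument over the columns of $S$. Its seed length is $O(N^2)$, and its additive stretch is $\Omega(N^2)$. By Theorem 1.4, its circuit size is $O(N^2)$. Iteration gives any polynomial output length at constant cost per bit. ∎

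### 6.2 Proof of Theorem 1.7, Part 2

By Theorem C, it suffices to perform $N^2$ bit-OTs with $O(N^2)$ gates, for some $N=\operatorname{poly}(\lambda)$. As in work on pseudorandom correlation generators [BCG+19], we first create additive shares of the product of two pseudorandom strings. Write $\odot$ for the entrywise product. Call a subprotocol *private* if each party's view can be simulated from that party's input.

**Parameters.** Auxiliary primitives use a security parameter $\kappa$ that is a small fixed power of $\lambda$. They remain secure against size $\operatorname{poly}(\lambda)$.

Fix $c\ge1$ so that generic secure evaluation, using Theorem C and the assumed OT, costs $\kappa^c$ per gate. Put $J=\kappa^{c+1}$ and $W=\kappa^{c'}$. The constant $c'$ is chosen so that $W$ exceeds every term written $\operatorname{poly}(\kappa)$ below; the exponents of these terms do not depend on $c'$. Then choose $\kappa$ small enough that $\eta JW\le1$.

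Low-noise LPN implies constant-noise LPN. So Part 1 gives a generator $G$ with seed length $\operatorname{poly}(\kappa)$, output length $W$ and size $O(W)$.

**Lemma 6.1.** *Suppose that a sender holds $v\in\mathbb F_2^{JW}$ and a receiver holds $e\in\mathbb F_2^{JW}$ of weight at most $\kappa$. They can privately compute additive shares of $v\odot e$ with $O(JW)$ gates.*

*Proof.* Split both vectors into $J$ segments of length $W$.

1. The sender chooses seeds $\sigma_j,\sigma'_j$ and sends $C_j=v_j+G(\sigma'_j)$ for every $j\in[J]$. Her share is $(G(\sigma_j))_j$.
2. The receiver chooses a set $X$ of exactly $\kappa$ segments that includes all nonzero segments of $e$. He gathers the triples $(j,C_j,e_j)$ for $j\in X$.
3. By generic secure evaluation, the receiver alone learns $\sigma_j$ for $j\notin X$, and
$$G(\sigma_j)+\big(C_j+G(\sigma'_j)\big)\odot e_j=G(\sigma_j)+v_j\odot e_j\qquad(j\in X).$$
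4. He expands the seeds he has learned, and returns the other $\kappa$ segments to their places. This is his share.

Gathering and returning segments use the network of Theorem B and its reverse, with a whole segment on each edge. The paths are found by a flow computation of size $\operatorname{poly}(\kappa)$. So steps 1, 2 and 4 cost $O(JW)$. The circuit evaluated in step 3 has size $O(\kappa W)+\operatorname{poly}(\kappa)$, so that step also costs $O(JW)$.

The sender receives no output from step 3. Apart from independent seeds, every string that the receiver learns is masked by $G$ applied to a separate seed that he does not learn. Hence the protocol is private. ∎

A vector drawn from $\mathrm{Ber}(\eta)^{JW}$ has weight greater than $\kappa$ with probability at most $1/\kappa!$. It can also be sampled, up to negligible error, with $O(JW)$ gates. First sample its weight and support with $\operatorname{poly}(\kappa)$ gates. Then write its nonzero segments with $O(\kappa^2W)$ gates, and route them to their places as above.

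**The protocol.** Let $N$ be a sufficiently large polynomial in $\lambda$ that is divisible by $JW$. Alice chooses and sends a uniform $B\in\mathbb F_2^{N\times\lambda}$. Alice and Bob respectively compute
$$Y=BS+E,\qquad Y'=BS'+E',$$
using private uniform matrices $S,S'\in\mathbb F_2^{\lambda\times N}$ and private noise matrices $E,E'$ of rate $\eta$. Then
$$Y\odot Y'=(BS)\odot(BS')+E\odot(BS')+Y\odot E'.$$

They share the last two terms by applying Lemma 6.1 to each window of $JW$ entries.

The first term equals $\tilde B\tilde S$. Here each row of $\tilde B$ is the tensor square of a row of $B$, and each column of $\tilde S$ is the tensor product of the corresponding columns of $S$ and $S'$. Generic secure evaluation gives the parties random additive shares of $\tilde S$ at cost $N\operatorname{poly}(\lambda)$. Each party multiplies its share by $\tilde B$.

By Theorem 1.4, all of this costs $O(N^2)+N\operatorname{poly}(\lambda)=O(N^2)$. The parties now hold matrices $Z$ and $Z'$ with $Z+Z'=Y\odot Y'$. The subprotocols are private, so LPN implies that $Y'$ is pseudorandom given Alice's view, and that $Y$ is pseudorandom given Bob's view.

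Each entry, with $z+z'=yy'$, now gives one OT. Suppose that Alice has bits $m_0,m_1$ and Bob has a choice bit $\beta$. Bob sends $d=\beta+y'$. Alice replies with
$$d_1=m_0+m_1+y,\qquad d_2=m_0+z+dy.$$
Bob outputs $d_2+z'+\beta d_1=m_\beta$.

The messages $d$ are jointly pseudorandom to Alice. The messages $d_1$ are jointly pseudorandom to Bob, and each $d_2$ is determined by his output and the rest of his view. This realizes $N^2$ bit-OTs with $O(N^2)$ gates. ∎
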